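\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\St}{\mathcal S}
\newcommand{\X}{\mathfrak X}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\bh}{\mathbf h}
\newcommand{\bff}{\mathbf f}
\newcommand{\bk}{\mathbf k}
\newcommand{\bH}{\mathbf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[KMP without RNP]{A Banach Space with the Krein--Milman Property and without the Radon--Nikod\'ym Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B22, 46B03, 46B20, 46A55, 47B38}

\begin{document}

\begin{abstract}
We construct a real Banach space with separable dual in which every closed bounded convex set is the closed convex hull of its extreme points, and into which some operator from $L_1$ is not completely continuous. Hence the Krein--Milman property of a Banach space implies neither the Radon--Nikod\'ym property nor the complete continuity property. The construction combines a coded norming set of bounded functions on the Cantor group with the interpolation method of Davis, Figiel, Johnson and Pe\l czy\'nski.
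\end{abstract}

\maketitle

A Banach space has the \emph{Krein--Milman property} (KMP) if each of its closed bounded convex subsets is the closed convex hull of its extreme points. It has the \emph{Radon--Nikod\'ym property} (RNP) if every operator from $L_1$ into it is representable. It has the weaker \emph{complete continuity property} (CCP) if every such operator sends weakly null sequences to norm null sequences. Lindenstrauss showed that the RNP implies the KMP [DU, Chapter~VII]. The converse has been an open problem since the 1970s; see [DU] and, for a recent statement, [A].

The converse is known in many cases. Huff and Morris [HM] proved it for dual spaces, and Bourgain and Talagrand [BT] for Banach lattices. Schachermayer proved it for spaces isomorphic to their squares [S1], and for strongly regular sets, $K$-convex spaces and subsets of spaces with an unconditional basis [S2]. Ho [H] showed that a space containing a complemented bush fails the KMP.

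Girardi and Johnson [GJ] proved that a space fails the CCP exactly when the Rademacher operator
\[
T_0\colon L_1\to\ell_\infty,\qquad T_0f=\Big(\int r_nf\,d\mu\Big)_{n\ge0},
\]
factors through it. Theorem~\ref{main} shows that even this strong failure of the RNP can occur in a space with the KMP, so the problem has a negative answer. Corollary~\ref{cor} deduces that the KMP passes neither to $\ell_2$-sums nor to Bochner spaces.

Several of the tools are classical. Coding by histories comes from Maurey and Rosenthal [MR], and its use in a recursively defined norming set from Gowers and Maurey [GM]. The passage from a convex set to a space is the interpolation method of [DFJP], used for related purposes in [GMS], [AD] and [AF]. Lemma~\ref{mart} is a form of Edgar's martingale argument [E].

Scalars are real, logarithms are to base $2$, and $C$ is an absolute constant that may change from line to line. We work on $\Delta=\{-1,1\}^{\mathbb N}$ with Haar measure $\mu$ and coordinate functions $r_1,r_2,\dots$, and put $r_0=1$. Let $\Sigma_N$ be the algebra generated by $r_0,\dots,r_N$, let $P_N$ be the corresponding conditional expectation, and let $Q_N=I-P_N$. The space $\St$ of \emph{step functions} consists of the functions measurable for some $\Sigma_N$. Its elements serve both as vectors and as functionals, through $\ip fx=\int fx\,d\mu$. Put
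\[
W=\{x\in\St:\|x\|_{L_1}\le1\}.
\]
A \emph{window} is an interval $E=(N,N']$ of integers with $0\le N<N'$; it \emph{starts} at $N$. We write $Ex=(P_{N'}-P_N)x$ and say that $x$ \emph{lives in} $E$ if $Ex=x$. Windows are \emph{successive} if each lies to the right of the preceding one.

To see what a counterexample must do, complete $L_1$ in a weaker norm for which the $P_N$ are uniformly bounded, and consider the closure of the probability densities. Its points are the probability measures $x$ for which $(P_Nx)$ converges. The obvious way to show that $x$ is not extreme is to split it into $1_Ax$ and $1_{A^c}x$. So we want the martingale of $x$ to converge while the martingales of its parts diverge. Our norm will permit such cancellation inside every relevant convex set. Multiplication by $1_A$ is then unavailable for localizing functionals, and the flags defined below take its place.

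\begin{theorem}\label{main}
There is a Banach space $\X$, containing $\St$ as a dense subspace, such that
\begin{enumerate}
\item $\X$ has the Krein--Milman property;
\item the identity on $\St$ extends to a bounded operator $L_1\to\X$ that is not completely continuous;
\item the projections $P_N$ determine a shrinking finite dimensional decomposition of $\X$.
\end{enumerate}
In particular $\X^*$ is separable, and $\X$ fails the CCP and the RNP.
\end{theorem}

We begin by constructing an auxiliary space $Z$. An \emph{exponent} is a number $\g\in\{1,\frac12,\frac14,\dots\}$. For a function $b\colon\Sigma_N\to\mathbb R$ with $b(\emptyset)=0$, not necessarily additive, let $[b]_\g$ be the least $c$ for which some probability $\lambda$ on $\Sigma_N$ satisfies
\[
|b(A)-b(A')|\le c\,\lambda(A\triangle A')^\g\qquad(A,A'\in\Sigma_N).
\]
Averaging the measures and using the concavity of $s\mapsto s^\g$, one sees that $[\,\cdot\,]_\g$ is a norm and that
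\begin{equation}\label{holder}
|b(A)|\le[b]_\g,\qquad [b]_{\g/2}\le[b]_\g,\qquad [bb']_\g\le2[b]_\g[b']_\g .
\end{equation}

A \emph{flag} with window $(N,N']$ is a family $\bh=(h_A)_{A\in\Sigma_N}$ of step functions, called its \emph{members}, such that $h_A$ lives in $(N,N']$ and vanishes off $A$. Its \emph{top} is $h=h_\Delta$; we always denote the top by the corresponding light letter. Its \emph{envelope} is the $\Sigma_{N'}$-measurable function
\[
|\bh|_\g(\omega)=[A\mapsto h_A(\omega)]_\g ,
\]
which dominates every $|h_A|$. There are two elementary operations on flags.
\begin{itemize}
\item The window may be enlarged. If it then starts at $N_0\le N$, we keep only the members with $A\in\Sigma_{N_0}$. This preserves the top and does not increase the envelope. Linear combinations of flags are formed in the smallest common window.
\item For $B\in\Sigma_N$, the \emph{cut} flag $\bh|B=(h_{A\cap B})_A$ has top $h_B$ and envelope at most $1_B|\bh|_\g$.
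\end{itemize}

Next comes the coding. A \emph{label} is a triple $(\g,m,s)$, where $\g$ is an exponent, $m\ge16$ is an integer, and $s$ is a finite, possibly empty, sequence of pairs $(j,y)$ with $j\in\mathbb N$ and $y\in\St$ rational valued. Give each $j\in\mathbb N$ a label $(\g_j,m_j,s_j)$, using every label infinitely often. We call the integers $j$ \emph{colors}. A \emph{chain of type} $(\g,m)$ is a sequence of such pairs $(j_i,y_i)_{i\le p}$, with $p\le m$, in which $j_i$ has the label
\[
\big(\g,\,m,\,((j_1,y_1),\dots,(j_{i-1},y_{i-1}))\big).
\]
The colors in a chain are distinct. Each of them determines the type of the chain and all the preceding pairs.

Choose parameters recursively as follows. Put $R_j=1+\sum_{i<j}n_i$ and take $0<\beta_j<\frac12$ with $R_j^{1/2-\beta_j}\le2$. Then take an even integer $L_j\ge R_j$ so large that, with $d_j=m_j^8L_j$ and $n_j=L_jd_j$,
\begin{equation}\label{growth}
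(R_j+\log n_j)\,n_j^{\beta_j}\le L_j/m_j^2 .
\end{equation}

Let $V\subset\St$ be absolutely convex. We define four kinds of objects \emph{over} $V$.
\begin{itemize}
\item A \emph{$j$-level} is a list of at most $L_j$ flags $\bh_l$, with successive windows and with all members in $m_j^4V$, such that $\sum_l|\bh_l|_{\g_j}\le1$.
\item A \emph{$j$-average} is $1/d_j$ times the sum of the tops of the flags in at most $d_j$ successive $j$-levels.
\item A \emph{$j$-flag} is a flag $\bff$ with $|\bff|_{\g_j}\le1$, each of whose members is a $j$-average formed inside the window of $\bff$.
\item A \emph{special function} is a function
\[
g=\frac{\g}{m}\sum_{i\in J}f_i .
\]
Here $(j_i,y_i)_{i\le p}$ is a chain of type $(\g,m)$ and $J\subset\{1,\dots,p\}$. The $\bff_i$, $i\in J$, are $j_i$-flags with successive windows, and every member of $\bff_i$ annihilates $y_i$.
\end{itemize}
A special function satisfies $\|g\|_\infty\le1$. Expanding the averages, we can write it as
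\begin{equation}\label{expand}
g=\sum_\alpha a_\alpha g_\alpha,\qquad \sum_\alpha a_\alpha^2\le\frac1m\le\frac1{16},
\end{equation}
where the \emph{constituents} $g_\alpha\in V$ live in successive windows. Indeed, a color $j$ contributes at most $n_j$ constituents, each with coefficient $a_\alpha=\g m^3/d_j\le1/L_j$.

Let $G_0$ be the absolutely convex hull of the constant $1$ and of all functions of supremum norm at most one that live in a window $(n-1,n]$. Let $G_{n+1}$ be the absolutely convex hull of $G_n$ and the special functions over $G_n$. Put $G=\bigcup_nG_n$, and let $Z$ be the completion of $\St$ under
\[
\|x\|=\sup_{g\in G}\ip gx\le\|x\|_{L_1}.
\]
Since $G_0$ spans $\St$, this is a norm and every step function acts continuously on $Z$.

From now on objects are over $G$ unless stated otherwise. Special functions over $G$ belong to $G$, since each involves only finitely many elements of $G$. A flag has \emph{size at most} $t$ if all its members lie in $tG$. Two observations will be used often.
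\begin{itemize}
\item[(F1)] The sum of the flags in at most $d_j$ successive $j$-levels, divided by $d_j$, is a $j$-flag. To exhibit the member indexed by $A$ as a $j$-average, cut each of the flags to $A$.
\item[(F2)] If $j$ occurs in a chain, then every $j$-flag has size at most $m_j/\g_j$. To see this, stop the chain at $j$, replace its last vector by $0$, and note that cuts of $j$-flags are $j$-flags.
\end{itemize}

The first lemma says that the tail of a norming functional is essentially the top of a flag.

\begin{lemma}\label{tail}
Let $g\in G$, let $N\ge0$ and let $\g$ be an exponent. Then $Q_Ng=h+e$, where $e\in3G$, $\|e\|_\infty\le3\g$, and $h$ is the top of a flag of size at most $3$ that starts at $N$ and satisfies $|\bh|_\g\le3$.
\end{lemma}

\begin{proof}
The functions $g$ with this property form an absolutely convex set. For a generator $g$ of $G_0$, either $Q_Ng=0$, or $Q_Ng=g$ and we use the flag $(1_Ag)_{A\in\Sigma_N}$, whose envelope is $|g|$.

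Assume the property for $G_n$, and let $g$ be special over $G_n$, of type $(\g',m)$. At most one constituent $g_\alpha$ has a window containing both $N$ and $N+1$. Thus $Q_Ng=h'+a_\alpha Q_Ng_\alpha$, where the last term may be absent and $h'$ collects the terms of \eqref{expand} that start at or after $N$.

The function $h'$ has two parts. The first is the top of $(\g'/m)\sum\bff_i$, the sum being over those $\bff_i$ that start at or after $N$. All members of this flag are special. The second comes from the one $\bff_i$, if any, whose window contains $N$ and $N+1$. By (F1) it is the top of $\g'/m$ times a $j_i$-flag. Using (F2), we conclude that $h'$ is the top of a flag $\bh'$ of size at most $2$ with $|\bh'|_{\g'}\le2\g'$.

If $\g'\ge\g$, then $|\bh'|_\g\le2$ and we put $h'$ into $h$. Otherwise $\|h'\|_\infty\le2\g$ and we put it into $e$. Now apply the inductive hypothesis to $g_\alpha$, noting that $a_\alpha\le\frac14$ and $2+\frac34\le3$.
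\end{proof}

It follows that $Q_NG\subset6G$, and that $EG\subset12G$ for every window $E$. In particular $P_Nx\to x$ for all $x\in Z$. Define the absolutely convex set
\[
D=B_Z\cap\bigcap_{k\ge1}\big(kW+2^{-k}B_Z\big).
\]
Then $W\subset D$ and $ED\subset12D$. Our main task is to show that every nonempty convex subset of $D$ that is closed in $Z$ has an extreme point. For $u\in D$, $t\ge1$ and $f\in tG$ we have
\begin{equation}\label{absorb}
|\ip fu|\le k\|f\|_\infty+t2^{-k}\qquad(k\ge1),
\end{equation}
and consequently
\begin{equation}\label{logbound}
|\ip fu|\le2+\log t\qquad\text{if }\|f\|_\infty\le1 .
\end{equation}

\begin{lemma}\label{cont}
If $\bh$ has size at most $t\ge1$, $|\bh|_\g\le1$ and $z\in D$, then
\[
[A\mapsto\ip{h_A}z]_{\g/2}\le Ct .
\]
\end{lemma}

\begin{proof}
Choose $w_k\in kW$ with $\|z-w_k\|\le2^{-k}$. By the triangle inequality, $[A\mapsto\ip{h_A}{w_k}]_\g\le k$. Let $\lambda_k$ be a corresponding probability, and put $\lambda=\sum_k\lambda_k/(k(k+1))$. With $s=\lambda(A\triangle A')^\g$ we obtain
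\[
|\ip{h_A-h_{A'}}z|\le k^2(k+1)s+2t2^{-k}\le C2^ks+2t2^{-k}\qquad(k\ge1).
\]
Take $2^{-k}\le\sqrt s\le2^{1-k}$, or let $k\to\infty$ if $s=0$.
\end{proof}

A \emph{$j$-vector} is a function $y=L_j^{-1}\sum_qu_q$ with at most $n_j$ \emph{blocks} $u_q\in25D$ living in successive windows. The next lemma is the source of all cancellation. It requires nothing further of the blocks.

\begin{lemma}\label{upper}
There is an absolute constant $C_0$ such that the following hold, with $\rho(m)=C_0m^{-1/2}\log m$.
\begin{itemize}
\item[(a)] Every $j$-vector has norm at most $C_0m_j^{-1}\log m_j$.
\item[(b)] Let $(j_i,y_i)_{i\le p}$ be a chain of type $(\g,m)$. Suppose that each $y_i$ is a $j_i$-vector and that the blocks of $y_1,\dots,y_p$, in this order, have successive windows. Then $\|y_1+\dots+y_p\|\le\rho(m)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix a $j$-vector $y=L^{-1}\sum u_q$, dropping the subscript $j$ from the parameters. Let $E_q$ be the window of $u_q$. For a set $I$ of indices put
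\[
S(g,I)=\sum_{q\in I}|\ip g{u_q}|,\qquad \eta=\frac{\log m}m,\qquad F(s)=(R+\log n)s^\beta+\eta L\sqrt{s/n}.
\]
We shall prove that
\begin{equation}\label{basic}
S(g,I)\le C_1F(|I|)\qquad(g\in G)
\end{equation}
with $C_1$ absolute. By \eqref{growth}, this gives (a). We may assume that $s=|I|\ge1$.

Split a special function as $g=g^++g^0+g^-$, according as the colors are greater than, equal to, or less than $j$. All three parts belong to $G$.

\emph{Greater colors.} The function $g^+$ is a combination of sums of levels, with positive coefficients of total at most $1$. These coefficients, and also the $a_\alpha$ in $g^+$, are at most $1/n$. The function $E_qg^+$ consists of the levels contained in $E_q$, whole constituents from at most two other levels, and the projections of at most two further constituents. Therefore
\[
\sum_q\|E_qg^+\|_\infty\le1+n\Big(\frac2n+\frac4n\Big)=7 .
\]
Since $E_qg^+\in12G$, \eqref{absorb} with $k=\lceil\log n\rceil$ gives
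\begin{equation}\label{high}
S(g^+,I)\le C\log n .
\end{equation}

\emph{The color $j$.} If $g^0\ne0$, it is $\g_j/m$ times a $j$-average. Let $k_{iq}$ be the number of flags in its $i$th level whose windows meet $E_q$. Let $P$ be the number of pairs $(i,q)$ with $q\in I$ and $k_{iq}\ge1$. Two families of $a$ and $b$ successive intervals have at most $a+b$ intersecting pairs. Hence $P\le d+s\le2n$ and $\sum k_{iq}\le2n$.

The sum of the tops counted by $k_{iq}$ has supremum norm at most $1$ and lies in $m^4k_{iq}G$. So \eqref{logbound} and Jensen's inequality yield
\[
S(g^0,I)\le\frac{25}{md}\sum_{k_{iq}\ge1}\big(2+\log(m^4k_{iq})\big)\le\frac C{md}\big(P\log m+\psi(P)\big),
\]
where $\psi(v)=v\log(8n/v)$ and $\psi(0)=0$. This function is increasing and concave on $[0,2n]$. Thus $\psi(P)\le\psi(d)+\psi(s)\le Cd\log n+C\sqrt{ns}$. As $n=Ld$, we obtain
\begin{equation}\label{equal}
S(g^0,I)\le CF(s).
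\end{equation}

\emph{Smaller colors.} The function $g^-$ has fewer than $R$ constituents $g_\alpha$. Let $I_\alpha$ consist of those $q\in I$ for which $E_q$ is contained in the window of $g_\alpha$. These sets are disjoint, and at most $2R$ other windows $E_q$ meet a constituent of $g^-$. So
\begin{equation}\label{low}
S(g^-,I)\le50R+\sum_\alpha a_\alpha S(g_\alpha,I_\alpha).
\end{equation}
By \eqref{expand} and H\"older's inequality,
\[
\sum_\alpha a_\alpha|I_\alpha|^\beta\le\tfrac14R^{1/2-\beta}s^\beta\le\tfrac12s^\beta,\qquad \sum_\alpha a_\alpha|I_\alpha|^{1/2}\le\tfrac14s^{1/2}.
\]

Now \eqref{basic} follows by induction on the generation of $g$. It holds on $G_0$ if $C_1\ge25$, because a generator acts on at most one block. It passes to absolutely convex hulls. If it holds for the constituents of a special $g$, then \eqref{high}--\eqref{low} give $S(g,I)\le(C+C_1/2)F(s)$, with $C$ independent of $C_1$. So any sufficiently large $C_1$ will do.

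(b) Again let $\eta=m^{-1}\log m$. By the same kind of induction we prove that
\begin{equation}\label{second}
\sum_{i\in I}|\ip g{y_i}|\le C_2\,\eta\sqrt{|I|}\qquad(g\in G,\ I\subset\{1,\dots,p\}).
\end{equation}
On $G_0$ this follows from (a). Let $g=\sum a_\alpha g_\alpha$ be special, and assume \eqref{second} for its constituents. Ignore zero vectors, and give $y_i$ the smallest window containing the windows of its blocks. The indices $i\in I$ for which this window lies inside that of a constituent contribute at most $\frac14C_2\eta\sqrt{|I|}$.

For each remaining $i$, let $b_i^2$ be the sum of $a_\alpha^2$ over the constituents whose windows meet that of $y_i$. Each $\alpha$ is counted at most twice, so $\sum b_i^2\le1$. Split $g=g_i^++g_i^0+g_i^-$ relative to the color $j_i$. By \eqref{growth}, \eqref{basic}, \eqref{high}, \eqref{low} and the Cauchy--Schwarz inequality,
\[
|\ip{g_i^+}{y_i}|+|\ip{g_i^-}{y_i}|\le C(m^{-2}+b_i\eta).
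\]
The part $g_i^0$ vanishes unless $j_i$ occurs in the chain defining $g$. If there are such indices, let $i_0$ be the largest. The label of $j_{i_0}$ shows that the two chains agree before position $i_0$. Hence $\ip{g_i^0}{y_i}=0$ for $i<i_0$, by the definition of a special function. For $i=i_0$ we have $|\ip{g_i^0}{y_i}|\le C\eta$ by (a).

The remaining indices therefore contribute at most $C\eta\sqrt{|I|}$. This proves \eqref{second} for a sufficiently large $C_2$, and (b) follows.
\end{proof}

Fix a nonempty convex set $K\subset D$ that is closed in $Z$. Identify $x\in K$ with $(P_Nx)_N$, and let $\widetilde K$ be the closure of $K$ in the product of the finite dimensional spaces $P_NZ$. It is compact and convex, and step functions act continuously on it. \emph{Open sets and neighborhoods will always refer to $\widetilde K$.}

A \emph{weight} is a rational valued step function $\chi$ with $0<\chi\le1$. For $t\ge1$, let $\F_t^{\g,\chi}$ be the class of flags of size at most $t$ with $|\bh|_\g\le\chi$. A \emph{test} is a pair $\tau=(N,\nu)$, where $\nu$ is a finite positive Borel measure on $\Delta$. A flag in $\F_t^{\g,\chi}$ \emph{passes} $\tau$ if it starts at or after $N$ and $\int|\bh|_\g\,d\nu\le1$. Tests are directed by increasing $N$ and $\nu$. We write $k\tau=(N,k\nu)$, so that a sum of $k$ flags passing $k\tau$ passes $\tau$.

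The \emph{capacity} at $x\in\widetilde K$ is
\[
\sigma_t^{\g,\chi}(x)=\inf_{\tau,\,O}\ \sup\big\{\ip hz:\ z\in K\cap O,\ \bh\in\F_t^{\g,\chi}\text{ passes }\tau\big\},
\]
where $O$ runs over the open neighborhoods of $x$. Capacity is upper semicontinuous in $x$ and increases with $t$ and $\chi$. By \eqref{logbound}, it lies in $[0,2+\log t]$. We omit superscripts that are fixed.

Here is the plan. We build a point $x\in K$ by a convergent sequence of small moves, during which we repeatedly attain almost the full capacity of each weight. A flag that nearly attains the capacity at $x$ must also be large on any convex component of $x$ that has large capacity. The coding allows a suitable difference of two such flags to have bounded norm, and these differences tend to zero on every vector of $Z$. It follows that the components of $x$ cannot concentrate their capacity on small sets. If $K$ had no extreme points, they could.

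The first step is to make flags nearly disjoint. All random pairs and random flags below take finitely many values, and their windows are nonrandom.

\begin{lemma}\label{sep}
Given $\g,\chi,t,L$ and $\e>0$, there is $\eta>0$ with the following property. Let $(z_l,\bh_l)$, $l\le L$, be independent random pairs in $K\times\F_t$, with successive windows and with $\E|\bh_l|_\g\le\eta$ everywhere on $\Delta$. Then there are random flags $\bh_l'\in\F_t$, with the same windows, such that
\[
|\bh_l'|_\g\le|\bh_l|_\g,\qquad \sum_l|\bh_l'|_\g\le\chi,\qquad \E\sum_l|\ip{H-h_l}{z_l}|<\e,
\]
where $H=\sum_lh_l'$.
\end{lemma}

\begin{proof}
Put
\[
B_l=\bigcup_{i<l}\{|\bh_i|_\g>\sqrt\eta\},\qquad \kappa=\Big(1+\frac{L\sqrt\eta}{\min\chi}\Big)^{-1},\qquad \bh_l'=\kappa\,(\bh_l|B_l^c).
\]
At each point of $\Delta$, at most one of the cut flags has envelope greater than $\sqrt\eta$. Hence $\sum_l|\bh_l'|_\g\le\kappa(\chi+L\sqrt\eta)\le\chi$.

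Let $\lambda_l$ be the random probability given by Lemma~\ref{cont} for $(z_l,\bh_l)$. It is independent of $B_l$, and each point of $\Delta$ belongs to $B_l$ with probability at most $L\sqrt\eta$. So $\E\lambda_l(B_l)\le L\sqrt\eta$, and
\[
\E|\ip{h_l'-h_l}{z_l}|\le Ct(L\sqrt\eta)^{\g/2}+(1-\kappa)t .
\]
For $i\ne l$, approximate $z_l$ within $2^{-k}$ by a vector $w_l\in kW$ depending only on $z_l$. By independence,
\[
\E|\ip{h_i'}{z_l}|\le\E\int|\bh_i|_\g|w_l|\,d\mu+t2^{-k}\le k\eta+t2^{-k}.
\]
Choose $k$ large and then $\eta$ small.
\end{proof}

\begin{lemma}\label{cap}
Fix $\g,\chi,t$ and $x\in K$.
\begin{itemize}
\item[(a)] Suppose that $k\in\mathbb N$ and $\sigma_{kt}(x)<c$. Then there are a test $\tau$ and a neighborhood $O$ of $x$ such that
\[
\sum_{l\le k}p_l\ip{h_l}{z_l}<c
\]
whenever $\sum_{l\le k}p_lz_l\in O$ is a convex combination of points of $K$ and the flags $\bh_l\in\F_t$ pass $\tau$.
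\item[(b)] Suppose that $c=0$ or $0<c<\sigma_t(x)$. Let $L\in\mathbb N$, a test $\tau$ and $\e>0$ be given. Then there are $x'\in K$, flags $\bh_1,\dots,\bh_L\in\F_t$ with successive windows $E_l$, and rational valued $u_l\in25D$ living in $E_l$, such that $\sum_l\bh_l$ passes $\tau$ and
\[
\sum_l|\bh_l|_\g\le\chi,\qquad \Big\|x'-x-\frac1L\sum_lu_l\Big\|<\e,\qquad \frac1L\sum_l\ip{h_l}{u_l}=c .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We start with a selection principle. Let $v\in\widetilde K$ and $c'<\sigma_t(v)$, and fix a neighborhood $O$ of $v$ and a test $(N,\nu)$. Call $(z,\bh)\in K\times\F_t$ \emph{good} if $z\in O$, $\bh$ passes the test, and $\ip hz>c'$. Then for every $\eta>0$ there is a random good pair with $\E|\bh|_\g<\eta$ on $\Delta$.

Indeed, otherwise we could separate the convex hull of the envelopes of good pairs from $\{\phi\in C(\Delta):\max\phi<\eta\}$. This would give a probability $\nu'$ with $\int|\bh|_\g\,d\nu'\ge\eta$ for every good pair. But some good pair passes $(N,\nu+2\nu'/\eta)$. The finitely many windows of a random good pair can be enlarged to a common one.

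(a) If the assertion fails, take a net of counterexamples indexed by $(\tau,O)$. Along a subnet, the coefficients converge to numbers $p_l$, the points converge to $v_l\in\widetilde K$, and $\ip{h_l}{z_l}\to c_l$. Then
\[
x=\sum p_lv_l,\qquad \sum p_lc_l\ge c,\qquad \sigma_t(v_l)\ge c_l .
\]
Fix a test $\tau$, a neighborhood $O$ of $x$ and $\e>0$. By the selection principle, choose independent random pairs $(z_l,\bh_l)$ that satisfy the hypotheses of Lemma~\ref{sep}. We can arrange that $\ip{h_l}{z_l}>c_l-\e$, that $\bh_l$ passes $k\tau$, and that the $z_l$ are so close to the $v_l$ that $z=\sum p_lz_l\in O$. For some outcome, Lemma~\ref{sep} gives a flag $\bH=\sum\bh_l'\in\F_{kt}$ that passes $\tau$ and has $\ip Hz>c-2\e$. Thus $\sigma_{kt}(x)\ge c$, a contradiction.

(b) If $c=0$, take zero flags, zero blocks and $x'=x$. Otherwise let $c<c'<\sigma_t(x)$ and $\tau=(N,\nu)$, and let $0<\xi<1$ be small. Choose $N_0\ge N$ with $\|Q_{N_0}x\|<\xi$. Given $N_{l-1}$, select a random pair $(z_l,\bh_l)$ such that $\bh_l$ passes $(N_{l-1},L\nu)$ and
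\[
\|P_{N_{l-1}}(z_l-x)\|<\xi,\qquad \ip{h_l}{z_l}>c'.
\]
Make its expected envelope as small as Lemma~\ref{sep} requires for the error $\xi$. Choose $N_l$ so large that $E_l=(N_{l-1},N_l]$ can serve as its window and that $\|Q_{N_l}(z_l-x)\|<\xi$ for every value of $z_l$.

Take these pairs independent, apply Lemma~\ref{sep}, and fix an outcome with $\sum_l|\ip{H-h_l}{z_l}|<\xi$. Put $x'=L^{-1}\sum z_l$. Since $E_l(z_l-x)\in24D$, there is a rational valued $u_l\in25D$, living in $E_l$, with $\|z_l-x-u_l\|<3\xi$. Then
\[
\ip{h_l'}{u_l}=\ip H{u_l}\ge\ip H{z_l}-4Lt\xi>c'-\xi-4Lt\xi .
\]
For small $\xi$ this exceeds $c$, and $3\xi<\e$. Multiply all the $\bh_l'$ by a common factor in $(0,1)$ to obtain the value $c$ exactly.
\end{proof}

Part (b) will be iterated. Let $j$ be a color with $t\le m_j^4$ and $\g_j\le\g$. A \emph{run of color $j$} from $x$ consists of $d_j$ applications of Lemma~\ref{cap}(b) with $L=L_j$. Each application is made at the point produced by the preceding one and uses windows beyond all earlier ones. The flags from one application form a $j$-level. Every point reached has the form $x+y$, with $y$ a rational valued $j$-vector, up to an error that we can make as small as we wish. If the first window is far enough out and the errors are small enough, all these points lie in a prescribed neighborhood of $x$. Of course, the hypothesis on the capacity must be checked at each point of the run.

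The next lemma shows that an upper bound for the capacity can be extended to flags of larger size by making a small move.

\begin{lemma}\label{exhaust}
Fix $\g,\chi$ and an integer $m\ge\max(16,1/\g)$. Let $O$ be open, $x\in K\cap O$ and $\sigma_{m^2}(x)<c$. Then there is $x'\in K\cap O$ with $\|x'-x\|\le2\rho(m)$ and $\sigma_{m^4}(x')<c$.
\end{lemma}

\begin{proof}
Choose $\sigma_{m^2}(x)<c'<c''<c$. After shrinking $O$, there is a test $\tau$ such that $\ip hz\le c'$ for all $z\in K\cap O$ and all $\bh\in\F_{m^2}$ passing $\tau$.

Suppose that there is no such $x'$, and let $j$ have the label $(\g,m,\emptyset)$. Make a run of color $j$ from $x$ inside $O$, with size $m^4$, value $c''$ and test $\tau$. By Lemma~\ref{upper} the run stays within $2\rho(m)$ of $x$. The capacity $\sigma_{m^4}$ is at least $c$ there, so the run can be completed.

Let $z$ be its last point and $y$ its $j$-vector. Let $\bff$ be the sum of its flags divided by $d_j$. By (F1) and (F2), $\bff$ has size at most $m/\g\le m^2$. Moreover $|\bff|_\g\le\chi$, the flag $\bff$ passes $\tau$, and $\ip fy=c''$. If the run starts at $N$, then
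\[
\ip fz\ge c''-m^2\big(\|Q_Nx\|+\|z-x-y\|\big).
\]
For large $N$ and small errors the right side exceeds $c'$, a contradiction.
\end{proof}

Call $c$ a \emph{floor} for a capacity on a set if $c=0$, or if $c>0$ and the capacity exceeds $c$ throughout that set. The essential feature of the next lemma is that its last bound does not depend on $m$.

\begin{lemma}\label{record}
Fix $\g$, weights $\chi,\chi'$, an integer $m\ge16$ and $1\le t\le m^4$. Let $O$ be open and $x\in K\cap O$. Let $c$ and $c'$ be floors for $\sigma_t^{\chi}$ and $\sigma_t^{\chi'}$ on
\[
U=\{z\in K\cap O:\|z-x\|\le2\rho(m)\}.
\]
Then for every test $\tau$ and every $\e>0$ there are $x'\in U$ and flags $\bH\in\F_{4m/\g}^{\chi}$, $\bH'\in\F_{4m/\g}^{\chi'}$, both passing $\tau$, such that
\[
|\ip H{x'}-c|<\e\qquad\text{and}\qquad c'H-cH'\in(Ct/\g)\,G .
\]
\end{lemma}

\begin{proof}
Make $m$ consecutive runs inside $O$, with size $t$ and test $\tau$. In each run, use $(\chi,c)$ at the odd steps and $(\chi',c')$ at the even steps. Let $y_i$ be the vector produced by the $i$th run. Before that run, choose its color $j_i$ with the label
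\[
\big(\g/2,\,m,\,((j_1,y_1),\dots,(j_{i-1},y_{i-1}))\big).
\]
Lemma~\ref{upper}(b) applies also when the last run is incomplete. So all the points reached lie in $U$, and the runs can be completed. Let $x'$ be the last point.

Let $\bff_i$ be the sum of the flags from the odd steps of the $i$th run, divided by $d_{j_i}$. Define $\bff_i'$ in the same way from the even steps, and give both the window of the whole run. By (F1) and (F2) they have size at most $2m/\g$. Thus
\[
\bH=\frac2m\sum_i\bff_i,\qquad \bH'=\frac2m\sum_i\bff_i'
\]
belong to the stated classes and pass $\tau$. Since $\ip H{\sum y_i}=c$, a late start and small errors ensure that $|\ip H{x'}-c|<\e$.

Put $b_i(A)=\ip{f_{i,A}}{y_i}$ and $b_i'(A)=\ip{f_{i,A}'}{y_i}$. Each of these set functions is $1/n_{j_i}$ times a sum of at most $n_{j_i}$ functions $A\mapsto\ip{h_A}u$, with $\bh$ of size at most $t$, $|\bh|_\g\le1$ and $u\in25D$. By Lemma~\ref{cont}, both $[b_i]_{\g/2}$ and $[b_i']_{\g/2}$ are at most $C_3t$, with $C_3$ absolute. Let $\kappa=1/(4C_3t)$, and define a flag $\bk_i$ by
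\[
k_{i,A}=\kappa\big(b_i'(A)f_{i,A}-b_i(A)f_{i,A}'\big).
\]
Every member of $\bk_i$ annihilates $y_i$, and $|\bk_i|_{\g/2}\le1$ by \eqref{holder}. Each member is a $j_i$-average: it is obtained by cutting the flags of the run to $A$ and multiplying them by scalars of modulus at most one. Hence $\bk_i$ is a $j_i$-flag. Since $b_i(\Delta)=c/2$ and $b_i'(\Delta)=c'/2$, the function
\[
\frac\g{2m}\sum_ik_i=\frac{\g\kappa}8\,(c'H-cH')
\]
is special and so belongs to $G$.
\end{proof}

We now construct the point announced earlier. Let $\Pi$ be the countable set of triples $\pi=(\g,\chi,\e)$ consisting of an exponent, a weight and a positive rational. Put $M_k=2^{2^k}$.

\begin{proposition}\label{good}
There are $x\in K$, numbers $c_\pi\ge0$ for $\pi\in\Pi$, neighborhoods $O_k$ of $x$, and tests $\tau_k=(N_k,\nu_k)$ with $N_k\ge k$, having the following properties. For all $\pi=(\g,\chi,\e)$ and $\pi'=(\g,\chi',\e')$ with the same exponent, and all sufficiently large $k$:
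\begin{itemize}
\item[(A)] If $\sum_{l\le k}p_lz_l\in O_k$ is a convex combination of points of $K$, and the flags $\bh_l\in\F_{k^2M_k}^{\g,\chi}$ pass $\tau_k$, then
\[
\sum_{l\le k}p_l\ip{h_l}{z_l}<c_\pi+\e .
\]
\item[(B)] There are $\bH\in\F_{kM_k}^{\g,\chi}$ and $\bH'\in\F_{kM_k}^{\g,\chi'}$, both passing $k\tau_k$, such that
\[
|\ip Hx-c_\pi|<1/k\qquad\text{and}\qquad c_{\pi'}H-c_\pi H'\in C_{\pi,\pi'}\,G,
\]
where $C_{\pi,\pi'}$ does not depend on $k$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\varrho_k=M_k^{-1/4}$. Since $M_{k+1}=M_k^2$, there is $k_0\ge4$ such that, for $k\ge k_0$, we have $k^3\le M_k$ and
\begin{equation}\label{budget}
\sum_{i\ge k}4i^2\rho(M_i)+\sum_{i>k}2i(2+2\log M_i)\varrho_i<\varrho_k .
\end{equation}
List $\Pi$ as $(\pi_k)_{k\ge k_0}$, with repetitions, so that the triple $\pi_k=(\g,\chi,\e)$ has $\g\ge4/k$ and $\e\ge1/k$.

We maintain a current point $z\in K$ and an open set $O$ containing it. The set $O$ only shrinks, and every move is made inside $O$. A triple becomes \emph{active} at the first stage at which it is listed. After step (i) of stage $k$, every active $\pi=(\g,\chi,\e)$ will satisfy
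\begin{equation}\label{invariant}
\sigma_{M_k^2}^{\g,\chi}<c_\pi+\e\quad\text{on }O .
\end{equation}
Start with any $z\in K$ and $O=\widetilde K$. Stage $k\ge k_0$ has four steps.

(i) If $\pi=\pi_k=(\g,\chi,\e)$ is new, put $t_\pi=M_k^2$ and $\sigma=\sigma_{t_\pi}^{\g,\chi}$. As long as some $z'\in K\cap O$ has $\|z'-z\|\le\varrho_k$ and $\sigma(z')\le\sigma(z)-\e/2$, move to $z'$. This stops after at most $2k(2+2\log M_k)$ moves. Then put
\[
c_\pi=\max(0,\sigma(z)-\e/2),\qquad U_\pi=\{z'\in K\cap O:\|z'-z\|\le\varrho_k\}.
\]
The number $c_\pi$ is a floor for $\sigma$ on $U_\pi$. By upper semicontinuity we can shrink $O$ so that \eqref{invariant} holds for $\pi$.

(ii) Apply Lemma~\ref{cap}(a), with $t=k^2M_k$, to each active triple. This is allowed by \eqref{invariant}, since $kt\le M_k^2$. We obtain a common test $\tau_k$ with $N_k\ge k$ and an open neighborhood $O_k\subset O$ of $z$ for which (A) holds. Replace $O$ by $O_k$.

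(iii) For each ordered pair of active triples $\pi,\pi'$ with the same exponent, apply Lemma~\ref{record}. Use $m=M_k$, $t=\max(t_\pi,t_{\pi'})$, the floors $c_\pi,c_{\pi'}$, the test $k\tau_k$ and the error $1/k$. Move to the resulting point, and shrink $O$ so that $|\ip H\cdot-c_\pi|<1/k$ on $O$.

(iv) For each active triple, apply Lemma~\ref{exhaust} with $m=M_k$ and $c=c_\pi+\e$. Move to the resulting point, and shrink $O$ so that \eqref{invariant} holds with $M_{k+1}^2=M_k^4$ in place of $M_k^2$. Finally, replace $O$ by an open neighborhood of $z$ whose closure lies in $O$.

At most $k$ triples are active at stage $k$. So the moves in (iii) and (iv) have total length at most $4k^2\rho(M_k)$. By \eqref{budget}, the set $U$ in each application of Lemma~\ref{record} is contained in $U_\pi\cap U_{\pi'}$, which justifies step (iii). Also by \eqref{budget}, the current points converge in norm to some $x\in K$. The last shrinking in (iv) ensures that $x$ belongs to every set $O$ that occurred. Properties (A) and (B) follow.
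\end{proof}

It remains to see what the absence of extreme points forces.

\begin{lemma}\label{mart}
Suppose that $K$ has no extreme point, and let $x\in K$. Then there is a $K$-valued martingale $(z_n)$ with mean $x$, adapted to finite algebras $\A_n$, that is not Cauchy in $L_1(Z)$.
\end{lemma}

\begin{proof}
Take a sequence $(g_n)$ in $G$ that separates the points of $Z$, and let $\varphi(z)=\sum2^{-n}\ip{g_n}z^2$. This function is bounded, continuous and strictly convex on $K$. For a Borel probability $\nu$ on $K$, let $\Phi(\nu)$ be the supremum of $\E\varphi(\zeta')$ over all pairs of $K$-valued random variables such that $\zeta$ has law $\nu$ and $\E(\zeta'\mid\zeta)=\zeta$. By disintegrating nearly optimal pairs, we obtain a Markov martingale $(\zeta_n)_{n\ge1}$ in $K$ with $\zeta_1=x$ and
\[
\E\varphi(\zeta_{n+1})\ge\Phi(\operatorname{law}\zeta_n)-1/n .
\]

Suppose that it converges in $L_1(Z)$ to $\zeta$. The set $\{(z,v):v\ne0,\ z\pm v\in K\}$ is Borel and projects onto $K$. By the Jankov--von Neumann theorem [K, Theorem~18.1] it has a universally measurable selection $z\mapsto v(z)$. Let $\zeta'=\zeta\pm v(\zeta)$, with an independent fair sign. Then $\E(\zeta'\mid\zeta_n)=\zeta_n$ for every $n$, and hence
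\[
\E\varphi(\zeta')\le\E\varphi(\zeta_{n+1})+1/n\longrightarrow\E\varphi(\zeta).
\]
This contradicts strict convexity. So $(\zeta_n)$ is not Cauchy.

Choose increasing finite algebras $\A_n$, contained in the $\sigma$-algebras generated by $\zeta_1,\dots,\zeta_n$, such that $z_n=\E(\zeta_n\mid\A_n)$ satisfies $\E\|z_n-\zeta_n\|\to0$. Then $(z_n)$ is the required martingale.
\end{proof}

\begin{proposition}\label{thin}
Suppose that $K$ has no extreme point, and let $x\in K$. Then there are an exponent $\g$ and numbers $t\ge1$, $\delta>0$ with the following property. For every $\theta>0$ there are a finite convex decomposition $x=\sum_ap_ax_a$, with $x_a\in K$, and weights $\chi_a$, such that
\[
\sum_ap_a\chi_a\le\theta\qquad\text{and}\qquad \sum_ap_a\,\sigma_t^{\g,\chi_a}(x_a)\ge\delta .
\]
\end{proposition}

\begin{proof}
Take the martingale from Lemma~\ref{mart}. Choose $\delta>0$ such that $\E\|z_{n'}-z_n\|>15\delta$ for arbitrarily large $n<n'$. By \eqref{absorb}, there is an exponent $\g$ such that $|\ip ez|\le\delta$ whenever $e\in3G$, $\|e\|_\infty\le3\g$ and $z\in D$. Put $t=16/\g$.

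Call a random flag \emph{standard} if it is measurable for some $\A_n$, has size at most $1$ and satisfies $|\bh|_\g\le1$. Its \emph{value} is $\E\ip h{z_n}$, which is the same for all large $n$.

\emph{Step 1. For every $N$ and $\eta>0$ there is a standard flag, starting at or after $N$, with value greater than $2\delta$ and with $\E|\bh|_\g\le\eta$ on $\Delta$.}

The finite dimensional martingale $(P_Nz_n)$ converges in mean. So there are arbitrarily large $n<n'$ and $\A_{n'}$-measurable $G$-valued $g$ with $\E\ip{Q_Ng}{z_{n'}-z_n}>14\delta$. Lemma~\ref{tail} gives an $\A_{n'}$-measurable flag $\bk$, with size and envelope at most $3$, such that $\E\ip k{z_{n'}-z_n}>12\delta$. The flag
\[
\tfrac16\big(\bk-\E(\bk\mid\A_n)\big)
\]
is standard, has value greater than $2\delta$, and has conditional mean zero given $\A_n$.

Choose $s$ such flags, with successive windows beyond $N$ and successive time intervals $(n,n']$. Enlarge their windows to start at $N$. For each fixed $\omega$, the set functions $A\mapsto h_A(\omega)$ are martingale differences in the unit ball of a finite dimensional normed space that depends only on $N$ and $\g$. So the average of the flags has expected envelope at most $C_{N,\g}/\sqrt s$, uniformly in $\omega$. This proves Step~1.

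\emph{Step 2. Given $\theta>0$, there is a random weight $\chi$, measurable for some $\A_{n_0}$, with $\E\chi\le\theta$ and the following property. For every $N$ and $\eta>0$ there is a standard flag, starting at or after $N$, with value greater than $\delta$, with $|\bh|_\g\le\chi$, and with $\E|\bh|_\g\le\eta$.}

Take a rational $0<\vartheta<\min(\frac12,\frac\theta3)$. By Step~1, choose standard flags $\bh_1,\bh_2,\dots$ with successive windows, with values greater than $2\delta$, and with $\E|\bh_i|_\g\le\vartheta^22^{-i}$. Consider the random sets
\[
U_n=\bigcup_{i\le n}\{|\bh_i|_\g>\vartheta\}.
\]
Each point of $\Delta$ belongs to $U_n$ with probability at most $\vartheta$.

For each $i$, choose $n$ so large that $\bh_1,\dots,\bh_i$ are $\A_n$-measurable, and let $\lambda_i$ be the random probability given by Lemma~\ref{cont} for $(z_n,\bh_i)$. Along a subsequence of the indices $i$, all the limits $\Lambda_n=\lim_i\E\lambda_i(U_n)$ exist. They increase with $n$ and are at most $1$.

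Let $\xi>0$, and choose $i_0$ with $\Lambda_n-\Lambda_{i_0}<\xi$ for all $n$. We can then choose $i_0<i_1<i_2<\cdots$ so that
\[
\E\lambda_{i_p}(U_{i_{p-1}}\setminus U_{i_0})<\xi\qquad(p\ge1).
\]
Let $\bk_p$ be $\bh_{i_p}$ cut to the complement of $U_{i_{p-1}}\setminus U_{i_0}$. Its value exceeds $2\delta-C\xi^{\g/2}$, and we take $\xi$ so small that this exceeds $\delta$.

At a point outside $U_{i_0}$, at most one $\bk_p$ has envelope greater than $\vartheta$. So the average of $s\ge1/\vartheta$ consecutive flags $\bk_p$ has envelope at most
\[
\chi=1_{U_{i_0}}+2\vartheta\,1_{U_{i_0}^c},
\]
and $\E\chi\le3\vartheta\le\theta$. Averages taken sufficiently far along the sequence have all the required properties.

\emph{Step 3.} Let $a$ run over the atoms of $\A_{n_0}$ with probability $p_a>0$. Let $x_a$ and $\chi_a$ be the values of $z_{n_0}$ and $\chi$ on $a$. Take a sequence of flags from Step~2 with $N\to\infty$ and $\eta\to0$. Pass to a subsequence along which their values conditioned on each $a$ converge, say to $\delta_a$. Then $\sum p_a\delta_a\ge\delta$, so it suffices to prove that
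\begin{equation}\label{atom}
\sigma_t^{\g,\chi_a}(x_a)\ge\delta_a .
\end{equation}

Fix $a$, a neighborhood $O$ of $x_a$, a test $\tau=(N,\nu)$ and $\e>0$. Choose a color $j$ with the label $(\g,16,\emptyset)$. Take it so large that the average of any $L_j$ independent $K$-valued random variables with mean $x_a$ lies in $O$ with probability greater than $1-\e$. This is possible by Chebyshev's inequality, since $O$ contains a neighborhood determined by finitely many coordinates.

Take $L_j$ independent copies of the probability space conditioned on $a$. From our sequence choose $n_j$ flags, indexed lexicographically by $(i,l)$ with $i\le d_j$ and $l\le L_j$. Require successive windows beyond $N$, conditional values greater than $\delta_a-\e$, and conditional expected envelopes at most a small $\eta$. Realize the flag with index $(i,l)$ on the $l$th copy. Let $z^l$ be the martingale on that copy at a sufficiently late time, and put $\bar z=L_j^{-1}\sum_lz^l$.

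For each $i$, apply Lemma~\ref{sep}, with weight $\chi_a$ and error $\e$, to these points and the flags indexed by $(i,l)$. This produces $d_j$ successive random $j$-levels. Let $\bff$ be the sum of all their flags divided by $d_j$. By (F1) and (F2), $\bff\in\F_t^{\g,\chi_a}$. Moreover
\[
\E\ip f{\bar z}\ge\delta_a-2\e,\qquad \E\int|\bff|_\g\,d\nu\le L_j\eta\,\nu(\Delta).
\]
For small $\eta$, the event that $\bar z\in O$ and $\bff$ passes $\tau$ has probability at least $1-2\e$. Since always $|\ip f{\bar z}|\le t$, the supremum corresponding to $(\tau,O)$ in the definition of capacity is at least $\delta_a-2\e-2t\e$. This proves \eqref{atom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $K$ has an extreme point. Suppose that it does not. Take $x$ from Proposition~\ref{good}, and then $\g,t,\delta$ from Proposition~\ref{thin}. The exponent $\g$ is fixed from now on.

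Property (A) has the following consequence. Let $x=\sum p_ax_a$ be a finite convex decomposition in $K$, let $\pi=(\g,\chi,\e)$, and let $k$ be large. If $\bh\in\F_{k^2M_k}^\chi$ passes $\tau_k$, then for each $a$
\begin{equation}\label{replace}
p_a\sigma_t^\chi(x_a)+\sum_{b\ne a}p_b\ip h{x_b}\le c_\pi+\e .
\end{equation}
Indeed, replace $x_a$ by a point of $K$ at which some flag in $\F_t^\chi$ passing $\tau_k$ has value at least $\sigma_t^\chi(x_a)-\xi$. This point can be taken so close to $x_a$ that the convex combination stays in $O_k$. Apply (A) and let $\xi\to0$.

Proposition~\ref{thin} with $\theta=1$ gives a decomposition in which $p_a\sigma_t^1(x_a)>0$ for some $a$, where the superscript denotes the constant weight $1$. Take a positive rational $\e_0$ less than half this number. Put $\pi_0=(\g,1,\e_0)$ and $c_0=c_{\pi_0}$. By \eqref{replace} with $\bh=0$, we have $c_0>\e_0$. So $c_0>0$, and the bound in (A) for $\pi_0$ is less than $2c_0$.

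Now choose $\theta>0$ with
\begin{equation}\label{theta}
(2tc_0+2)\sqrt\theta<\delta/2 .
\end{equation}
Take the decomposition $x=\sum_{a\le n}p_ax_a$ and the weights $\chi_a$ given by Proposition~\ref{thin} for this $\theta$. Choose a rational $0<\e<\delta/(2n)$, and write
\[
c_a=c_{(\g,\chi_a,\e)},\qquad s_a=\sigma_t^{\chi_a}(x_a)\in[0,t]\qquad(1\le a\le n).
\]
For large $k$, let $\bH_a,\bH_a'$ be the flags given by (B) for the pair $(\g,\chi_a,\e),\pi_0$. We let $k\to\infty$, with everything else fixed.

The flag $\theta^{-1}\sum p_a\bH_a$ has envelope at most $1$. When $k\ge1/\theta$, it has size at most $k^2M_k$ and passes $\tau_k$. Apply (A) for $\pi_0$ to this flag at the point $x$. Since $\ip{H_a}x\to c_a$, we get
\begin{equation}\label{smallc}
\sum_ap_ac_a\le2c_0\theta .
\end{equation}
Apply (A) for $\pi_0$ once more, using at $x_a$ either $\bH_a'$ or the zero flag. This gives
\begin{equation}\label{compare}
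\sum_ap_a\ip{H_a'}{x_a}^+\le2c_0 .
\end{equation}

The functionals $c_0H_a-c_aH_a'$ are bounded in $Z^*$ independently of $k$, and they live beyond $N_k$. Hence they tend to zero at $x_a$. Combining this with \eqref{replace} for $\bh=\bH_a$, and with $\ip{H_a}x\to c_a$, we obtain
\[
p_as_a\le p_a\ip{H_a}{x_a}+\e+o(1)=\frac{c_a}{c_0}\,p_a\ip{H_a'}{x_a}+\e+o(1).
\]
By \eqref{compare}, the indices with $c_a\le\sqrt\theta$ therefore contribute at most $2\sqrt\theta+n\e$ to $\sum p_as_a$. By \eqref{smallc}, the other indices have total probability at most $2c_0\sqrt\theta$, so they contribute at most $2tc_0\sqrt\theta$. In view of \eqref{theta},
\[
\delta\le\sum_ap_as_a\le(2tc_0+2)\sqrt\theta+n\e<\delta .
\]
This contradiction shows that \emph{every nonempty convex subset of $D$ that is closed in $Z$ has an extreme point}.

We now interpolate as in [DFJP]. Let $\|\cdot\|_k$ be the gauge of $kW+2^{-k}B_Z$, which is an equivalent norm on $Z$. Define
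\[
\X=\Big\{x\in Z:\ \|x\|_\X=\Big(\sum_{k\ge1}\|x\|_k^2\Big)^{1/2}<\infty\Big\}.
\]
This is a Banach space, namely the diagonal of the $\ell_2$-sum of the spaces $(Z,\|\cdot\|_k)$. Its open unit ball is contained in $2D$. A bounded sequence in an $\ell_2$-sum that converges in every coordinate converges weakly. Thus:
\begin{itemize}
\item[$(*)$] if a bounded sequence in $\X$ converges in $Z$, then its limit belongs to $\X$ and the sequence converges to it weakly in $\X$.
\end{itemize}

By $(*)$, every closed bounded convex subset of $\X$ is closed in $Z$; compare [NR]. A positive multiple of such a set lies in $D$, so the set has an extreme point if it is nonempty. By a theorem of Lindenstrauss ([L]; see also [DU, Chapter~VII]), a Banach space in which every nonempty closed bounded convex set has an extreme point has the KMP. This proves (1).

For $x\in\St$ we have $\|x\|_k\le\|x\|_{L_1}/k$, and hence $\|x\|_\X\le2\|x\|_{L_1}$. The sequence $(r_n)$ is weakly null in $L_1$. On the other hand $r_n\in G_0$, so $\|r_n\|_\X\ge\|r_n\|/2\ge1/2$. This proves (2).

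The projections $P_N$ have norm at most $7$ for each of the norms $\|\cdot\|_k$. By dominated convergence, $P_Nx\to x$ in $\X$ for every $x\in\X$. So $\St$ is dense and the $P_N$ determine a finite dimensional decomposition. If it were not shrinking, some $x^*\in\X^*$ would be bounded below by a positive number on a block sequence $(u_q)$ in the open unit ball. The average of $L_j$ terms of this sequence, taken beyond the first, is a $j$-vector. Choose colors with $m_j\to\infty$. By Lemma~\ref{upper}(a) the averages tend to zero in $Z$, and by $(*)$ they tend to zero weakly in $\X$. This contradiction proves (3).
\end{proof}

The space $\X$ also shows how differently the KMP and the RNP behave under standard constructions.

\begin{corollary}\label{cor}
The operator $T_0$, regarded as a map from $L_1$ into $c_0$, factors through a Banach space $\X$ such that both $\X$ and $\X^*$ have the KMP. The spaces $\ell_2(\X)$ and $L_2(\mu;\X)$ fail the KMP.
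\end{corollary}

\begin{proof}
Let $\X$ be the space of Theorem~\ref{main}. Since $r_n\in G$ and $\St$ is dense, $x\mapsto(\ip{r_n}x)_{n\ge0}$ is a bounded operator from $\X$ into $c_0$. Its composition with the operator in (2) is $T_0$. The space $\X^*$ is a separable dual, so it has the RNP and hence the KMP [DU].

Both $\ell_2(\X)$ and $L_2(\mu;\X)$ contain $\X$, so they fail the RNP. Each is isomorphic to its square, and for such spaces the RNP and the KMP are equivalent [S1].
\end{proof}

By the same theorem of Schachermayer, $\X$ is not isomorphic to $\X\oplus\X$. We do not know whether $\X\oplus\X$ has the KMP.

\end{document}
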